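\documentclass[10pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Fr}{\mathcal{O}}
\newcommand{\En}{\mathcal{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{remark*}{Remark}

\begin{document}

\title{The optimal prefactor for wrinkling of an annular thin film\\ in three-dimensional elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

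\begin{abstract}
A thin annular sheet wrinkles when it is pulled hard enough at its inner boundary. Bella and Kohn showed, in nonlinear three-dimensional elasticity, that the least energy per unit thickness exceeds its relaxed value by an amount comparable to the thickness $h$. We prove that this excess is $\En_1h+o(h)$, and we characterize $\En_1$ as the least energy per unit length of a family of inextensible plane curves. The prefactor was previously identified only in models of F\"oppl--von K\'arm\'an type, where the slopes are infinitesimal. Our result allows finite strains and finite slopes, needs fewer assumptions on the material than the earlier scaling law, and covers all tensile loads that do not collapse the hole. We also show that deformations with excess energy of order $h$ must refine their wrinkles indefinitely at the edge of the wrinkled region.
\end{abstract}

\section{Introduction}

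The stretched annulus is a basic example of wrinkling driven by tension. If the load on the inner boundary is large enough, the material circles near the hole are drawn inwards, and they buckle to accommodate their length. Bella and Kohn~\cite{BK} studied this problem in nonlinear three-dimensional elasticity. They proved that the energy per unit thickness $E_h$ of a sheet of thickness $h$ satisfies
\begin{equation}\label{BKlaw}
 \En_0+C_1h\le \inf E_h\le \En_0+C_2h ,
\end{equation}
where $\En_0$ is the minimum of the relaxed problem and $0<C_1<C_2$.

In this paper we close the gap in~\eqref{BKlaw}. Our main result (Theorem~\ref{thm-3d}) is the expansion
\[
 \inf E_h=\En_0+\En_1h+o(h),
\]
with $\En_1$ given by a variational problem that does not involve $h$. As a by-product we answer a question from~\cite{BK}: a cascade of ever finer wrinkles is necessary for the optimal scaling (Theorem~\ref{thm-cascade}).

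\subsection{Context}

The extent of the wrinkled region is determined by tension field theory, that is, by the relaxed energy~\cite{Pipkin}. Davidovitch et al.~\cite{Dav} analyzed the next order for the annulus within an ansatz. The upper bound in~\eqref{BKlaw} was obtained by repeatedly doubling the number of wrinkles, as in earlier work on blisters~\cite{BCDM}.

The first result on the prefactor is due to Bella~\cite{Bella}. For a model problem of F\"oppl--von K\'arm\'an type on a rectangle, he showed that $(\min E_h-\En_0)/h$ converges and described the limit by scalar variational problems. Bella and Marziani~\cite{BM} proved the corresponding $\Gamma$-convergence. The work closest to ours is that of Marziani~\cite{Mar}, who recently obtained the $\Gamma$-limit for the annulus in the F\"oppl--von K\'arm\'an theory.

In these papers the excess length constrains only the \emph{average} of the squared slope. Fourier modes can therefore be superposed, and the limit is a convex problem for the distribution of frequencies. In the setting of~\eqref{BKlaw} the slopes are of order one. The constraint is then pointwise and non-convex, and a different method is needed. To our knowledge, even the existence of the limit was open in this setting.

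We borrow several tools. The lower bound uses geometric rigidity~\cite{FJM,ADD}, and it identifies the bending strain as in the derivation of plate theory by Friesecke, James, and M\"uller~\cite{FJM}. The description of a microstructure by a translation-invariant probability measure is familiar from the work of Alberti and M\"uller~\cite{AM} and of Sandier and Serfaty~\cite{SS}. We enforce positivity of the determinant using a theorem of Koumatos, Rindler, and Wiedemann~\cite{KRW}.

\subsection{The main idea}

The relaxed solution maps the circle of radius $r$ to the circle of radius $v(r)$, while the material would like it to have length $2\pi\rho(r)\ge2\pi v(r)$. Wrinkles have wavelength of order $\sqrt h$, so we set $t=\theta/\sqrt h$ and magnify by $h^{-1/2}$. Each material circle then becomes a curve $t\mapsto v(r)t+\gamma(r,t)$ in the plane orthogonal to the radius, which we identify with $\C$. The limiting problem is to minimize the average in $t$ of
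\[
 \int a(r)|\gamma_r|^2+b(r)|\gamma_{tt}|^2\ud r\qquad\text{subject to}\qquad|v+\gamma_t|=\rho .
\]
The first term is the cost of tilting the radial lines, which are under tension. The second is the cost of bending the circles.

For the lower bound we work on sectors of angle $P\sqrt h$, impose no condition on their sides, and let $P\to\infty$ at the end. The upper bound is harder. An optimal $\gamma$ is not known to be periodic or smooth. The constraint, which degenerates at the edge of the wrinkled region, obstructs the usual cutting and mollifying.

We therefore leave $\gamma$ almost unchanged. We select it from a stationary ergodic minimizer, so that it returns arbitrarily close to its initial state. This lets us close it up around the annulus with a single seam. We smooth only the normal, and only on the scale of the thickness. A shear strain remains, which would contribute at order $h$. Minimality forces its mean to vanish, so it can be removed by a radial correction.

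Section~\ref{sec-model} describes the model, and Section~\ref{sec-relax} the relaxed problem. The limiting problem is studied in Section~\ref{sec-limit}. Section~\ref{sec-3d} contains the main theorem and its proof, and Section~\ref{sec-cascade} concerns the cascade. We end with a discussion and an appendix of technical lemmas.

We use cylindrical coordinates $(r,\theta,x_3)$ and the rotation $\Fr=(e_r|e_\theta|e_3)$. We identify $\R^3$ with $\R\times\C$ by $x\mapsto(x_1,x_2+ix_3)$. For $|\tau|=1$ we write $R_\tau(x_1,z)=(x_1,\tau z)$, and $K$ denotes the group of these rotations.

\section{The model}\label{sec-model}

Let $I=(R_{in},R_{out})$ with $R_{in}>0$, and let $\Omega_h=\{r\in I,\ |x_3|<h/2\}$. Radial dead loads $T_{in}$ and $T_{out}$ pull on the two lateral boundaries. As in~\cite{BK}, the total energy per unit thickness of $u\in W^{1,p}(\Omega_h;\R^3)$ is
\[
 E_h(u)=\frac1h\int_{\Omega_h}W(Du)\ud x+\frac{T_{in}}h\int_{\{r=R_{in}\}}u\cdot e_r\ud S-\frac{T_{out}}h\int_{\{r=R_{out}\}}u\cdot e_r\ud S .
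\]
If $\det F>0$, then $W(F)$ is a function $f$ of the singular values of $F$. Otherwise $W(F)=+\infty$. We assume the following.
\begin{itemize}
\item[(H1)] $f\in C^2((0,\infty)^3)$ is symmetric, $f\ge0=f(1,1,1)$, and $D^2f>0$.
\item[(H2)] $f(\lambda)\ge c|\lambda|^p-C$ with $1<p\le2$, and $f(\lambda)\le C(1+|\lambda|^2)$ when $\lambda_1\lambda_2\lambda_3=1$.
\item[(H3)] For all $s_1,s_2\ge0$ the function $f(\lambda)-s_1\lambda_1-s_2\lambda_2$ attains its minimum in $(0,\infty)^3$.
\end{itemize}

\begin{remark*}
Every density considered in~\cite{BK} satisfies {\rm(H1)--(H3)}. There $f\in C^2([0,\infty)^3)$ and $0<D^2f\le C$, and the optimal stretch in the thickness direction is taken to be positive. The latter gives {\rm(H3)}, because $\lambda_3$ is the smallest component of the minimizer over $[0,\infty)^3$. We do not need the upper bound on $D^2f$, nor the further inequalities imposed in~\cite{BK} on the natural width and on the derivatives of the density. For example, we allow the compressible neo-Hookean density $\frac12(|F|^2-3)+\frac1\alpha((\det F)^{-\alpha}-1)$, $\alpha>0$.
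\end{remark*}

\section{The relaxed problem}\label{sec-relax}

For $s=(s_1,s_2)\in[0,\infty)^2$ let $\lambda(s)$ be the minimizer in (H3), and let $-g(s)$ be the minimum. Since $\nabla f(\lambda(s))=(s_1,s_2,0)$, the map $s\mapsto\lambda(s)$ is $C^1$. Moreover $\nabla g=(\lambda_1,\lambda_2)$ and $D^2g>0$. By symmetry and strict convexity, $\lambda_i-\lambda_j$ has the same sign as $s_i-s_j$, where $s_3=0$.

The relaxed solution is the map $v(r)e_r$ described by the next theorem. Its radial and hoop stresses are $\sigma_1$ and $\sigma_2$.

\begin{theorem}\label{thm-rel}
Let $0<T_{in}R_{in}<T_{out}R_{out}$. There are unique Lipschitz functions $v$, $\sigma_1>0$, $\sigma_2\ge0$ on $\bar I$ such that, with $\lambda=\lambda(\sigma_1,\sigma_2)$ and $\rho=r\lambda_2$,
\begin{equation}\label{EL}
\begin{gathered}
 (r\sigma_1)'=\sigma_2,\qquad\sigma_1(R_{in})=T_{in},\qquad\sigma_1(R_{out})=T_{out},\\
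 v'=\lambda_1,\qquad v\le\rho,\qquad\sigma_2(\rho-v)=0 .
\end{gathered}
\end{equation}
\end{theorem}

\begin{proof}
As $f$ is finite, $g$ is superlinear, so $\lambda_2(s_1,\cdot)$ increases to infinity. Hence the equation $\lambda_2(s_1,\hat s)=\max\{y,\lambda_2(s_1,0)\}$ defines a locally Lipschitz function $\hat s(s_1,y)\ge0$. Put $\Psi=R_{out}T_{out}$ and consider
\[
 \psi'=\hat s(s_1,v/r),\qquad v'=\lambda_1\big(s_1,\hat s(s_1,v/r)\big),\qquad s_1=\min\{\psi,\Psi\}/r,
\]
with $\psi(R_{in})=R_{in}T_{in}$ and $v(R_{in})=v_0$. If $\hat s>s_1$ then $\lambda_1<\lambda_2=v/r$. Therefore $0<v'\le C+v_+/r$, and the solution exists on $\bar I$. The function $\psi$ is constant when $v_0$ is very negative, and $\psi(R_{out})\to\infty$ as $v_0\to\infty$. So $\psi(R_{out})=\Psi$ for some $v_0$. Since $\psi$ is non-decreasing, $\sigma_1=\psi/r$ and $\sigma_2=\psi'$ solve~\eqref{EL}.

Let $\Delta$ denote the difference between two solutions. The last two conditions in~\eqref{EL} give $\Delta\sigma_2\,\Delta(\rho-v)\le0$, whence
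\[
 0=\int_I(r\,\Delta\sigma_1\Delta v)'\ud r\ge\int_I(\Delta\sigma_1\Delta\lambda_1+\Delta\sigma_2\Delta\lambda_2)\,r\ud r .
\]
Strict convexity of $g$ shows that the stresses agree. They determine $v'$, and they determine $v=\rho$ on the set $\{\sigma_2>0\}$. This set is non-empty because $\int_I\sigma_2=T_{out}R_{out}-T_{in}R_{in}>0$.
\end{proof}

For the rest of the paper we assume
\begin{equation}\label{loads}
 0<T_{in}R_{in}<T_{out}R_{out}\qquad\text{and}\qquad v(R_{in})>0 .
\end{equation}
These conditions say that the relaxed solution does not collapse the hole. We call $\T=\{\sigma_2>0\}$ the \emph{taut} region and $\{v<\rho\}$ the \emph{wrinkled} region. The loads treated in~\cite[Theorem 1]{BK} satisfy~\eqref{loads}. For them $\T=(L,R_{out}]$, and $\rho-v$ vanishes linearly as $r\nearrow L$. We do not assume this structure.

\subsection{The excess energy}

From now on $\lambda_i$ and $f_{ij}=\partial_{ij}f(\lambda)$ are regarded as functions of $r$. We set $\Lambda=\diag(\lambda_1,\lambda_2,\lambda_3)$ and
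\[
 \En_0=-2\pi\int_Ig(\sigma_1,\sigma_2)\,r\ud r,\qquad \Phi(r,F)=W(F)-\sigma_1F_{11}-\sigma_2F_{22}+g(\sigma_1,\sigma_2).
\]
The field $\sigma_1e_r\otimes e_r+\sigma_2e_\theta\otimes e_\theta$ is divergence free and balances the loads. An integration by parts gives
\begin{equation}\label{excess}
 E_h(u)-\En_0=\frac1h\int_{\Omega_h}\Phi(r,F)\ud x,\qquad F=\Fr^TDu\,\Fr .
\end{equation}
Note that $\Phi(r,R_\tau F)=\Phi(r,F)$ when $r\notin\T$. Let $\omega(s)=\min\{s^2,s^p\}$. The following lemma is proved in the Appendix.

\begin{lemma}\label{lm-phi}
\begin{itemize}
\item[(i)] $\Phi(r,F)\ge c\,\omega(\dist(F,K\Lambda(r)))$ for all $r$ and $F$, with $c>0$.
\item[(ii)] If $r\in\T$ and $\Phi(r,F_n)\to0$, then $F_n\to\Lambda(r)$.
\item[(iii)] $\Phi(r,\Lambda+G)=\frac12Q_r(G)+o(|G|^2)$ as $G\to0$, uniformly in $r$, where $Q_r=D^2W(\Lambda(r))\ge0$. If $r\notin\T$, then $\lambda_1>\lambda_2=\lambda_3$ and
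\begin{equation}\label{Q}
\begin{aligned}
 Q_r(G)={}&\sum_{i,j}f_{ij}G_{ii}G_{jj}+\frac{f_{22}-f_{23}}2(G_{23}+G_{32})^2\\
 &+\sum_{j=2,3}\bigg[\frac{\sigma_1}{\lambda_1}G_{j1}^2+\frac{\sigma_1\lambda_1}{\lambda_1^2-\lambda_j^2}\Big(G_{1j}+\frac{\lambda_j}{\lambda_1}G_{j1}\Big)^2\bigg].
\end{aligned}
\end{equation}
\end{itemize}
\end{lemma}

\section{The limiting problem}\label{sec-limit}

We define two positive continuous coefficients,
\begin{equation}\label{ab}
 a(r)=\frac{r\sigma_1}{2\lambda_1},\qquad b(r)=\frac1{24r^3}\Big(f_{22}-\frac{f_{23}^2}{f_{33}}\Big).
\end{equation}
For an interval $J$, let $\A(J)$ consist of all $\gamma:I\times J\to\C$ such that $\gamma,\gamma_r,\gamma_t,\gamma_{tt}$ are square integrable on bounded sets and
\begin{equation}\label{constraint}
 |v+\gamma_t|=\rho\ \text{ a.e.},\qquad\gamma=0\ \text{ on }\T\times J .
\end{equation}
We set
\[
 \J(\gamma;J)=\int_J\int_Ia|\gamma_r|^2+b|\gamma_{tt}|^2\ud r\ud t,\qquad m(P)=\inf_{\gamma\in\A((0,P))}\J(\gamma;(0,P)).
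\]
The unit tangent $\tau$ and its rate of turning $\kappa$ are defined by $v+\gamma_t=\rho\tau$ and $\tau_t=i\kappa\tau$. Thus $|\gamma_{tt}|=\rho|\kappa|$.

\begin{lemma}\label{lm-compact}
If $J$ is bounded, the sublevel sets of $\J(\cdot\,;J)$ in $\A(J)$ are compact in $L^2(I\times J)$.
\end{lemma}

\begin{proof}
We have $|\gamma_t|\le2\rho$, and $\gamma$ vanishes on $\T$. So a sublevel set is bounded in $H^1$ and precompact in $L^2$. Since $\gamma_{tt}$ is bounded in $L^2$, interpolation shows that convergence of $\gamma$ in $L^2$ implies convergence of $\gamma_t$ in $L^2$. Hence~\eqref{constraint} passes to the limit, and $\J$ is lower semicontinuous.
\end{proof}

\begin{theorem}\label{thm-limit}
The limit
\[
 m_*=\lim_{P\to\infty}\frac{m(P)}P=\sup_{P>0}\frac{m(P)}P
\]
exists and is finite. It is positive if and only if the wrinkled region is non-empty.
\end{theorem}

\begin{proof}
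By restriction, $m(P+P')\ge m(P)+m(P')$. So the limit exists and equals the supremum. If $v\equiv\rho$, then $\gamma=0$ is admissible and $m_*=0$. Otherwise $m(1)>0$: by Lemma~\ref{lm-compact}, $m(1)=0$ would yield an admissible $\gamma$ with $\gamma_r=0$, hence $\gamma=0$, which violates~\eqref{constraint}.

To prove finiteness we use a version of the cascade of~\cite{BK}. For $d\in(0,1]$ we choose an odd $2\pi$-periodic function $\vartheta(d,\cdot)$ such that $\cos\vartheta$ has mean $1-d$. Let $d_0>0$ be small. For $d\ge d_0$ we take $\vartheta=A\sin t$, where $J_0(A)=1-d$ and $A$ does not exceed the first zero of the Bessel function $J_0$. This $A$ is smooth in $d\in[d_0,1]$. For $4^{-j-1}d_0\le d\le4^{-j}d_0$, $j\ge0$, we take
\[
 \vartheta=A\big(\cos\alpha\,\sin2^jt+\sin\alpha\,\sin2^{j+1}t\big),\qquad\alpha=\tfrac{2\pi}3(1-4^jd/d_0)\in[0,\tfrac\pi2].
\]
The mean of $1-\cos\vartheta$ has the form $\frac14A^2(1+A^2k(A,\alpha))$, with $k$ smooth and independent of $j$. By the implicit function theorem it equals $d$ when $A$ is a certain smooth function of $(\sqrt d,\alpha)$ that vanishes at $d=0$. The resulting $\vartheta$ is continuous in $d$, and
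\[
 |\vartheta|\le Cd^{1/2},\qquad|\vartheta_d|\le Cd^{-1/2},\qquad|\vartheta_t|\le C .
\]
Let $\Gamma(d,t)=\int_0^t(e^{i\vartheta}-1+d)\ud t'$ and $\Gamma(0,t)=0$. On each of the above ranges of $d$, the function $\Gamma$ has a fixed period in $t$, of size at most $Cd^{1/2}$. Therefore $|\Gamma|\le Cd$ and $|\Gamma_d|+|\Gamma_{tt}|\le C$. The function $\gamma=\rho\,\Gamma(1-v/\rho,t)$ belongs to $\A(\R)$, and $\gamma_r,\gamma_{tt}$ are bounded. Thus $m(P)\le CP$.
\end{proof}

\subsection{An optimal profile on the whole line}

With $\gamma\in\A(\R)$ we associate three fields, which will be the optimal corrections to the deformation:
\begin{equation}\label{correctors}
 \xi_*=\re\gamma-\frac\rho{\lambda_1}\re(\bar\tau\gamma_r),\qquad
 \eta_*=-\frac{\lambda_3}{\lambda_1}\im(\bar\tau\gamma_r),\qquad
 \beta_*=\frac{f_{23}\lambda_3}{f_{33}\,r}\,\tau_t .
\end{equation}
We measure functions on $I\times\R$ by the seminorm
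\[
 [\phi]^2=\limsup_{\ell\to\infty}\frac1\ell\int_0^\ell\int_I|\phi|^2\ud r\ud t .
\]
Both $\gamma$ and $\tau$ are continuous functions of $t$ with values in $L^2(I)$. We use these representatives.

\begin{prop}\label{prop-profile}
There is $\gamma\in\A(\R)$ with the following properties.
\begin{itemize}
\item[(a)] $\J(\gamma;(0,\ell))/\ell\to m_*$ as $\ell\to\infty$.
\item[(b)] In the seminorm $[\,\cdot\,]$, each of $\gamma_r,\tau_t,\eta_*,\beta_*$ is a limit of bounded Lipschitz functions, and $\xi_*$ is a limit of $t$-derivatives of bounded Lipschitz functions.
\item[(c)] For every $\delta>0$ there is a set $\Theta_\delta\subset(0,\infty)$, whose asymptotic density exists and is positive, such that
\[
 \|\gamma(\cdot,t)-\gamma(\cdot,t')\|_{H^1(I)}+\|\tau(\cdot,t)-\tau(\cdot,t')\|_{L^2(I)}\le\delta\qquad\text{for }t,t'\in\Theta_\delta .
\]
\end{itemize}
\end{prop}

\begin{proof}
We work with probability measures on the Polish space $X=L^2_{loc}(\R;L^2(I;\C))$. A measure is called stationary if it is invariant under translations in $t$. We use the ergodic decomposition and the mean and pointwise ergodic theorems for flows (see~\cite{EW}).

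\medskip{\bf\noindent Step 1: A stationary minimizer.}
The energy of a stationary measure on $\A(\R)$ is $\EE\,\J(\gamma;(0,1))$. It is at least $m_*$, since it equals $P^{-1}\EE\,\J(\gamma;(0,P))\ge m(P)/P$ for every integer $P$.

Let $\gamma^P$ attain $m(P)$, and extend it by zero. Let $\mu_P$ be the law of $\gamma^P(\cdot,\cdot+s)$, where $s$ is uniformly distributed in $(0,P)$. Put $\J_n(\gamma)=\J(\gamma;(-n,n))$ if the restriction of $\gamma$ lies in $\A((-n,n))$, and $\J_n(\gamma)=\infty$ otherwise. For every $M>0$,
\[
 \int\min\{\J_n,M\}\ud\mu_P\le2nm_*+\frac{2nM}P .
\]
By Lemma~\ref{lm-compact}, each $\J_n$ is lower semicontinuous and the sequence $(\mu_P)_{P\in\mathbb N}$ is tight. A limit point $\mu$ is stationary, because a translation by $s$ changes $\mu_P$ by at most $2|s|/P$ in total variation. It satisfies $\int\J_n\ud\mu\le2nm_*$ for all $n$. So $\mu$ is concentrated on $\A(\R)$ and has energy $m_*$. Almost every ergodic component of $\mu$ then has energy $m_*$ as well, and we may assume that $\mu$ is ergodic.

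\medskip{\bf\noindent Step 2: The mean of $\xi_*$ vanishes.}
By stationarity, the expectations below depend on $r$ only. The field $\gamma-\EE\gamma$ is stationary and admissible, and its energy is $m_*-\int_Ia|(\EE\gamma)'|^2$. Hence $\EE\gamma_r=0$. Since $\gamma=0$ on $\T$, also $\EE\gamma=0$.

For $\varphi\in C^1(\bar I)$ the field $\gamma(r,t+\varphi(r))$ is also stationary and admissible. Its energy is
\[
 m_*+\int_Ia\big(2\varphi'\,\EE\re(\bar\gamma_t\gamma_r)+\varphi'^2\,\EE|\gamma_t|^2\big)\ud r .
\]
This is at least $m_*$ for all $\varphi$, so $\EE\re(\bar\gamma_t\gamma_r)=0$ for a.e.\ $r$. As $\rho\bar\tau=v+\bar\gamma_t$, we conclude that $\EE\xi_*=0$.

\medskip{\bf\noindent Step 3: Choice of a sample.}
Consider a field $\phi$ that depends on $\gamma$ in a translation-equivariant way, and set $\|\phi\|_\mu^2=\EE\int_0^1\int_I|\phi|^2$. If this is finite, the pointwise ergodic theorem gives $[\phi]=\|\phi\|_\mu$ almost surely. By truncating and mollifying $\phi$ we obtain bounded Lipschitz equivariant fields $\phi^n$ with $\|\phi^n-\phi\|_\mu\to0$. This applies to all five fields in (b).

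For $\xi_*$ we go on to define the bounded Lipschitz field
\[
 \xi(r,t)=-\frac1N\int_0^N(N-s)\,\xi_*^n(r,t+s)\ud s,\qquad\text{so that}\qquad\xi_t=\xi_*^n-\frac1N\int_0^N\xi_*^n(r,t+s)\ud s .
\]
By the mean ergodic theorem, the last average tends to $\EE\xi_*^n$ as $N\to\infty$. By Step 2, $\|\EE\xi_*^n\|_\mu\le\|\xi_*^n-\xi_*\|_\mu$. So $\|\xi_t-\xi_*\|_\mu$ can be made arbitrarily small. Only countably many fields are needed, and therefore (a) and (b) hold almost surely.

Finally, $Z(t)=(\gamma(\cdot,t),\tau(\cdot,t))$ lies in the separable space $H^1(I)\times L^2(I)$ for a.e.\ $t$. Given a rational $\delta>0$, there is a ball $B$ of diameter at most $\delta$ with $\EE\,|\{t\in(0,1):Z(t)\in B\}|>0$. Almost surely, $\{t>0:Z(t)\in B\}$ has this number as its density. This gives (c).
\end{proof}

\section{The 3D result}\label{sec-3d}

\begin{theorem}\label{thm-3d}
Assume {\rm(H1)--(H3)} and~\eqref{loads}. Then
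\[
 \lim_{h\to0}\frac1h\Big(\inf_{u\in W^{1,p}(\Omega_h;\R^3)}E_h(u)-\En_0\Big)=\En_1:=2\pi m_* .
\]
The constant $\En_1$ is finite, and it is positive exactly when the wrinkled region is non-empty.
\end{theorem}

In particular $\En_0=\lim_{h\to0}\inf E_h$, so $\En_0$ agrees with the constant in~\eqref{BKlaw}. The last sentence of the theorem is Theorem~\ref{thm-limit}. It remains to prove the two inequalities.

\subsection{The upper bound}

Let $\gamma$ be given by Proposition~\ref{prop-profile}, and fix $\delta\in(0,1)$. The constants $C$ in this subsection do not depend on $\delta$ or $h$.

\medskip{\bf\noindent Step 1: Truncation of the density.}
Let $\widehat W=\min\{W,C_0(1+|F|^2)\}$, and define $\widehat E_h$ and $\widehat\Phi$ with $\widehat W$ in place of $W$. We take $C_0$ so large that $\widehat W=W$ near the matrices $\Lambda(r)$ and that Lemma~\ref{lm-det} applies. By that lemma, it suffices to find $u\in H^1$ with small $\widehat E_h(u)$. By Lemma~\ref{lm-phi}(iii),
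\begin{equation}\label{hatphi}
 \widehat\Phi(r,\Lambda+G)\le\tfrac12Q_r(G)+\varpi(|G|)\,|G|^2\qquad\text{for all }r\text{ and }G,
\end{equation}
where $\varpi\ge0$ is bounded and $\varpi(0+)=0$.

\medskip{\bf\noindent Step 2: Closing up the profile.}
Translating $\gamma$ in $t$ preserves (a)--(c), so we may assume that the estimate in (c) also holds with $t'=0$. Since $\Theta_\delta$ has a positive density, there are $\ell=\ell(h)\in\Theta_\delta$ with $\ell\sqrt h\to2\pi$. We set
\[
 \eps=2\pi/\ell,\qquad\nu=h/\eps^2\to1,\qquad\theta=\eps t,\qquad x_3=\eps^2\zeta .
\]
Thus $0<t<\ell$ and $|\zeta|<\nu/2$. The mismatches
\[
 q=\gamma(\cdot,\ell)-\gamma(\cdot,0),\qquad j=\tau(\cdot,\ell)-\tau(\cdot,0)
\]
satisfy $\|q\|_{H^1(I)}+\|j\|_{L^2(I)}\le\delta$.

Write $\phi^\#$ for the $\ell$-periodic extension of $\phi|_{I\times[0,\ell)}$, and let $\|\phi\|^2=\ell^{-1}\int_0^\ell\int_I|\phi|^2$. We write $\phi\approx\phi'$ if $\limsup_{h\to0}\|\phi-\phi'\|\le C\delta$; for functions of $\zeta$ this is meant uniformly in $\zeta$. The function $\tilde\gamma=(\gamma-tq/\ell)^\#$ is locally in $H^1$, and
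\begin{equation}\label{tildegamma}
 \tilde\gamma\approx\gamma,\qquad\tilde\gamma_r\approx\gamma_r,\qquad v+\tilde\gamma_t=\rho\tau^\#-\frac{\eps q}{2\pi}.
\end{equation}

\medskip{\bf\noindent Step 3: Smoothing the tangent.}
Define
\[
 n(r,t)=\frac1{2\eps}\int_{-\eps}^\eps\tau^\#(r,t+s)\ud s=\frac1\rho\Big(v+\frac{\eps q}{2\pi}+\frac{\tilde\gamma(r,t+\eps)-\tilde\gamma(r,t-\eps)}{2\eps}\Big).
\]
Then $n$ is locally in $H^1$ and $|n|\le1$. We claim that
\begin{equation}\label{director}
 n_t\approx\tau_t,\qquad\eps^{-1}(n-\tau)\approx0,\qquad\eps n_r\approx0 .
\end{equation}
For $\phi=\gamma_r$ and for $\phi=\tau_t$ we have
\begin{equation}\label{transl}
 \sup_{|s|\le2\eps}\|\phi^\#(\cdot,\cdot+s)-\phi^\#\|\to0 .
\end{equation}
Indeed, this is clear for bounded Lipschitz functions, and it extends to $\phi$ by property (b).

Put $k=(\tau_t)^\#$. The $t$-derivative of $\tau^\#$ consists of $k$ and of jumps $-j$ at the multiples of $\ell$. Hence
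\[
 n_t=\frac1{2\eps}\int_{-\eps}^\eps k(t+s)\ud s+E_1,\qquad
 \frac{n-\tau^\#}\eps=\frac1{2\eps^2}\int_0^\eps(\eps-s)\big(k(t+s)-k(t-s)\big)\ud s+E_2 .
\]
Here $E_1$ and $E_2$ vanish unless $\dist(t,\ell\mathbb Z)\le\eps$, and $|E_i|\le|j|/(2\eps)$. Therefore
\[
 \|E_i\|^2\le\frac{\|j\|_{L^2(I)}^2}{2\eps\ell}\le\frac{\delta^2}{4\pi}.
\]
Together with~\eqref{transl} this proves the first two claims in~\eqref{director}. For the third, differentiate the second formula for $n$ in $r$. Up to an error of order $\eps$ in norm, $\eps n_r$ equals $(\tilde\gamma_r(t+\eps)-\tilde\gamma_r(t-\eps))/(2\rho)$. This is $\approx0$ by~\eqref{tildegamma} and~\eqref{transl}.

\medskip{\bf\noindent Step 4: The deformation.}
By (b) there are bounded Lipschitz functions $\xi,\eta$ (real) and $\beta$ (complex), independent of $h$, with
\[
 \xi_t\approx\xi_*,\qquad\eta\approx\eta_*,\qquad\beta\approx\beta_* .
\]
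We multiply them by the cut-off $\min\{t,\ell-t,1\}$ and keep their names. The three relations persist, and the functions are now periodic. Define $u\in H^1(\Omega_h;\R^3)$ by
\[
 \Fr^Tu=\Big(v+\eps^2\xi+\eps^3\zeta\eta,\ \ \eps\tilde\gamma+\eps^2\zeta\,i\lambda_3n+\tfrac12\eps^3\zeta^2\beta\Big)\in\R\times\C .
\]
If $\Fr^Tu=(y,z)$, the columns of $F=\Fr^TDu\,\Fr$ are $(y_r,z_r)$, $r^{-1}(y_\theta-\re z,\,z_\theta+y)$, and $(\partial_3y,\partial_3z)$. Up to uniform errors of order $\eps^2$, with constants depending on $\delta$, we find on $I\times(0,\ell)$
\begin{align*}
 Fe_1&=\big(\lambda_1,\ \eps\tilde\gamma_r+\eps^2\zeta\,i(\lambda_3n)_r\big),\\
 Fe_2&=r^{-1}\big(\eps(\xi_t-\re\tilde\gamma),\ \rho\tau-\eps q/2\pi+\eps\zeta\,i\lambda_3n_t\big),\\
 Fe_3&=\big(\eps\eta,\ i\lambda_3n+\eps\zeta\beta\big).
\end{align*}
Write $F=R_\tau(\Lambda+\eps G_h)$. By~\eqref{correctors}, \eqref{tildegamma}, and~\eqref{director},
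\[
 G_h\approx G:=\begin{pmatrix}
 0&-\frac{\lambda_2}{\lambda_1}\re(\bar\tau\gamma_r)&-\frac{\lambda_3}{\lambda_1}\im(\bar\tau\gamma_r)\\[3pt]
 \re(\bar\tau\gamma_r)&-\zeta\lambda_3\kappa/r&0\\[3pt]
 \im(\bar\tau\gamma_r)&0&\frac{f_{23}}{f_{33}}\zeta\lambda_3\kappa/r
 \end{pmatrix}.
\]
Comparing with~\eqref{Q} and~\eqref{ab}, we obtain
\begin{equation}\label{QG}
 \tfrac r2\,Q_r(G)=a|\gamma_r|^2+12\zeta^2\,b|\gamma_{tt}|^2 .
\end{equation}
For $r\in\T$ both sides vanish.

\medskip{\bf\noindent Step 5: The energy.}
For every $r$ either $\sigma_2=0$ or $\tau=1$. Hence $\widehat\Phi(r,F)=\widehat\Phi(r,\Lambda+\eps G_h)$. By~\eqref{excess} for $\widehat E_h$, and by~\eqref{hatphi},
\[
 \frac{\widehat E_h(u)-\En_0}h\le\frac{2\pi}{\nu^2\ell}\int_{-\nu/2}^{\nu/2}\int_0^\ell\int_I\Big(\tfrac12Q_r(G_h)+\varpi(\eps|G_h|)|G_h|^2\Big)r\ud r\ud t\ud\zeta .
\]
By~\eqref{QG} and property (a), the first term contributes at most $2\pi m_*+C\delta$ in the limit. The second term is bounded by $C|G_h-G|^2+2\varpi(\eps|G_h|)|G|^2$. Now $\eps\|G_h\|\to0$ and $|G|\le C(|\gamma_r|+|\tau_t|)$. By (b), the functions $\gamma_r$ and $\tau_t$ are bounded up to arbitrarily small errors in norm. So the average of $\varpi(\eps|G_h|)|G|^2$ tends to zero. We conclude that
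\[
 \limsup_{h\to0}\frac{\inf E_h-\En_0}h\le2\pi m_*+C\delta .
\]
Letting $\delta\to0$ proves the upper bound.

\subsection{The lower bound}

Now let $\eps=\sqrt h$, $\theta=\eps t$, and $x_3=\eps^2\zeta$. Fix $P>0$. The box $U=I\times(0,P)\times(-\frac12,\frac12)$ represents a thin sector, whose rescaled excess energy is
\[
 \J_h(u)=\eps^{-2}\int_U\Phi(r,F)\,r\ud r\ud t\ud\zeta .
\]
The problem is invariant under rotations about the $x_3$-axis. Averaging over the position of the sector and using~\eqref{excess}, we get
\begin{equation}\label{average}
 \text{average of }\J_h(u)=\frac P{2\pi}\,\frac{E_h(u)-\En_0}h .
\end{equation}

\begin{prop}\label{prop-sector}
Let $h\to0$ and $\J_h(u_h)\le C$. Then there are a subsequence, constants $c_h\in\R^3$, a function $\bar w(r)$, and $\gamma\in\A((0,P))$ such that
\[
 w_h:=\eps^{-1}(u_h-ve_r)-c_h\to(0,\gamma)+\bar w\ \text{ in }L^p(U),\qquad\J(\gamma;(0,P))\le\liminf\J_h(u_h).
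\]
\end{prop}

The proposition implies $\liminf_{h\to0}\inf\J_h\ge m(P)$. By~\eqref{average},
\[
 \liminf_{h\to0}\frac{\inf E_h-\En_0}h\ge\frac{2\pi m(P)}P .
\]
Letting $P\to\infty$ completes the proof of Theorem~\ref{thm-3d}.

\begin{proof}[Proof of Proposition~\ref{prop-sector}]
Let $F_h=\Fr^TDu_h\Fr$. Note that $\Fr$ tends to the identity uniformly on $U$.

\medskip{\bf\noindent Step 1: Approximation by rotations.}
Divide $U$ into congruent cells $V$, with sides comparable to $\eps^2$ in $r$, comparable to $\eps$ in $t$, and equal to $1$ in $\zeta$. Let $V'$ be the union of $V$ and its neighbors in the $t$-direction. Fix a point $(r_0,\theta_0)$ of $V$. In the coordinates
\[
 y=\big(\lambda_1(r_0)r,\ r_0\lambda_2(r_0)\theta,\ \lambda_3(r_0)x_3\big)
\]
the set $V'$ is a rectangular box with all sides comparable to $h$. Since $\Lambda$ is Lipschitz, $|\Fr(\theta_0)^TD_yu_h-F_h\Lambda^{-1}|\le Ch|F_h|$ on $V'$. Lemmas~\ref{lm-rigid} and~\ref{lm-phi}(i) therefore give $R\in SO(3)$ with
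\begin{equation}\label{cell}
 \int_{V'}\omega(|F_h-R\Lambda|)\le C\int_{V'}\big(\Phi(r,F_h)+h^2\big).
\end{equation}
We have $\dist(R,K)\le C|F_h-R\Lambda|+C\dist(F_h,K\Lambda)$ pointwise. So~\eqref{cell} remains true when $R$ is replaced by a nearest element $R_{\tau_V}$ of $K$.

If $V_1$ and $V_2$ are neighbors in $t$, then $V_1'$ and $V_2'$ overlap. Consequently
\[
 |V_1|\,|\tau_{V_1}-\tau_{V_2}|^2\le C\int_{V_1'\cup V_2'}\big(\Phi(r,F_h)+h^2\big).
\]
Let $\tau_h(r,t)=\tau_V$ on $V$, and define $G_h$ by $F_h=R_{\tau_h}(\Lambda+\eps G_h)$. Summing over the cells gives
\begin{equation}\label{apriori}
 \int_U\omega(\eps|G_h|)\le C\eps^2,\qquad\|\tau_h(\cdot,\cdot+s)-\tau_h\|_{L^2(I\times(0,P-s))}\le C(s+\eps).
\end{equation}
In particular $G_h$ is bounded in $L^p$, and we may assume $G_h\rightharpoonup G$. Let $\chi_h$ be the characteristic function of $\{|G_h|\le\eps^{-1/2}\}$. Then $\chi_h\to1$ in measure and $\chi_hG_h$ is bounded in $L^2$. Hence $\chi_hG_h\rightharpoonup G$ in $L^2$.

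\medskip{\bf\noindent Step 2: Compactness.}
We compute
\begin{equation}\label{dw}
 \partial_rw_h=\Fr R_{\tau_h}G_he_1,\qquad\partial_tw_h=\Fr(rF_he_2-ve_2),\qquad\partial_\zeta w_h=\eps\,\Fr F_he_3 .
\end{equation}
Choose $c_h$ so that $w_h$ has mean zero. A subsequence of $w_h$ then converges, weakly in $W^{1,p}(U)$ and strongly in $L^p(U)$, to a function $w=(w_1,z)$ independent of $\zeta$. Moreover $\partial_tw_h-(0,\rho\tau_h-v)\to0$ in $L^p$.

It follows that, for fixed $s$, the average of $\tau_h$ over $(t,t+s)$ converges in $L^p$. By~\eqref{apriori} this average is within $C(s+\eps)$ of $\tau_h$ in $L^2$. Since $|\tau_h|=1$ and $s$ is arbitrary, $\tau_h$ converges in $L^2$ to some $\tau$. We obtain
\[
 |\tau|=1,\qquad\tau_t=i\kappa\tau\in L^2,\qquad\partial_tw_1=0,\qquad v+z_t=\rho\tau .
\]
Along a subsequence $\Phi(r,F_h)\to0$ a.e. By Lemma~\ref{lm-phi}(ii), $\tau=1$ for $r\in\T$, and so $z_t=0$ there.

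\medskip{\bf\noindent Step 3: The limiting strain.}
The first identity in~\eqref{dw} gives $R_\tau Ge_1=w_r$. Thus $z_r\in L^2$, the entry $G_{11}$ does not depend on $\zeta$, and $G_{21}^2+G_{31}^2=|z_r|^2$.

Equality of the mixed derivatives of $u_h$ reads $\partial_\zeta(\Fr F_he_2)=\frac\eps r\,\partial_t(\Fr F_he_3)$. Since $\Fr R_{\tau_h}\Lambda e_2$ does not depend on $\zeta$, this means
\[
 \partial_\zeta(\Fr R_{\tau_h}G_he_2)=\frac1r\,\partial_t(\Fr F_he_3)
\]
in distributions. In the limit, $\partial_\zeta(R_\tau Ge_2)=\frac{\lambda_3}r(0,i\tau_t)$. Hence
\[
 G_{22}=G_{22}^0(r,t)-\zeta\lambda_3\kappa/r
\]
for some function $G_{22}^0$.

\medskip{\bf\noindent Step 4: The energy.}
Let $U'$ be the part of $U$ where $r\notin\T$. There $\Phi(r,F_h)=\Phi(r,\Lambda+\eps G_h)$. We use $\Phi\ge0$, Lemma~\ref{lm-phi}(iii) on $\{\chi_h=1\}$, and weak lower semicontinuity. This gives
\[
 \liminf\J_h(u_h)\ge\int_{U'}\frac r2\,Q_r(G).
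\]
Minimizing $\sum f_{ij}G_{ii}G_{jj}$ over $G_{33}$ leaves a positive definite form in $(G_{11},G_{22})$. The coefficient of $G_{22}^2$ in this form is $f_{22}-f_{23}^2/f_{33}$. By Step 3, the terms linear in $\zeta$ integrate to zero. Using~\eqref{Q} and $|z_{tt}|=r\lambda_3|\kappa|$, we obtain
\[
 \int_{-1/2}^{1/2}\frac r2\,Q_r(G)\ud\zeta\ge a|z_r|^2+b|z_{tt}|^2\qquad\text{for }r\notin\T .
\]
Finally let $\gamma=z-P^{-1}\int_0^Pz\ud t$. This function vanishes for $r\in\T$, so $\gamma\in\A((0,P))$. Subtracting the mean does not increase $\int_0^P|z_r|^2\ud t$, and the proposition follows.
\end{proof}

\section{The cascade is necessary}\label{sec-cascade}

In the F\"oppl--von K\'arm\'an models, infinitely many frequencies appear at the edge of the wrinkled region (see~\cite{Bella,BM,Mar}). We now show that such refinement is forced in three-dimensional elasticity as well, for every sequence with the optimal scaling.

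Given $u_h$, let $d_h(r,\theta)$ be the average of $u_h-ve_r$ over the thickness. For $s>0$ set
\[
 N_h(r,s)=\frac1{2\pi}\int_0^{2\pi}\min\bigg\{\frac{|d_h(r,\theta+s\sqrt h)-d_h(r,\theta)|^2}{s^2h},\ 4\rho^2\bigg\}\ud\theta .
\]
This is the mean square slope seen at angular resolution $s\sqrt h$. Much finer wrinkles contribute little to it. The truncation only serves to handle $p<2$.

\begin{theorem}\label{thm-cascade}
Under the hypotheses of Theorem~\ref{thm-3d}, let $E_h(u_h)\le\En_0+Mh$. Let $s>0$, and let $N(\cdot,s)$ be a weak-$*$ limit point of $N_h(\cdot,s)$ in $L^\infty(I)$ as $h\to0$. Then
\begin{equation}\label{cascade}
 \int_I\big|N(r,s)-(\rho^2-v^2)\big|\ud r\le CMs^2,\qquad\int_{I\setminus\overline\T}\frac{N(r,s)}{\dist(r,\T)^2}\ud r\le\frac{CM}{s^2},
\end{equation}
where $C$ depends only on $f$, the radii, and the loads.
\end{theorem}

\begin{remark*}
In the setting of~\cite{BK}, $\rho^2-v^2$ is comparable to $L-r$ for $r<L$ near $L$. The ratio $N/(\rho^2-v^2)$ measures the share of the excess length that is carried by wrinkles no finer than $s\sqrt h$. By the first estimate, this share tends to $1$ in the mean as $s\to0$, at any fixed distance from $L$. By the second, it is integrable against $\ud r/(L-r)$ for every $s$, so it cannot stay bounded away from zero near $L$. Thus arbitrarily small multiples of the length $\sqrt h$ occur as $r\nearrow L$.
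\end{remark*}

\begin{proof}
Write $\Delta_s\gamma=(\gamma(r,t+s)-\gamma(r,t))/s$, and let $P>s$. Suppose that $\varphi\in L^\infty(I)$, $\alpha>0$, and $\beta\in\R$ satisfy
\begin{equation}\label{transfer}
 \int_0^{P-s}\int_I\varphi\,|\Delta_s\gamma|^2\le\alpha\J(\gamma;(0,P))+\beta\qquad\text{for all }\gamma\in\A((0,P)).
\end{equation}
We claim that, for small $h$, every deformation of the sector satisfies the same inequality with $\beta+1$ in place of $\beta$, with $\J_h$ in place of $\J$, and with the integrand of $N_h$ in place of $|\Delta_s\gamma|^2$. Indeed, along a sequence of counterexamples $\J_h$ would be bounded, because the left side is bounded. Since $|\Delta_s\gamma|\le2\rho$, Proposition~\ref{prop-sector} would then produce a counterexample to~\eqref{transfer}. Averaging over the position of the sector and using~\eqref{average}, we get
\begin{equation}\label{transfer2}
 (P-s)\int_I\varphi\,N(r,s)\ud r\le\frac{\alpha PM}{2\pi}+\beta+1 .
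\end{equation}

Take first $\varphi=\min\{k,\dist(r,\T)^{-2}\}$. Since $\gamma$ vanishes on $\T$, Hardy's inequality gives~\eqref{transfer} with $\alpha=C/s^2$ and $\beta=0$. Letting $P\to\infty$ and then $k\to\infty$ in~\eqref{transfer2} proves the second estimate.

Next let $|\varphi|\le1$, and let $\tau^s$ be the average of $\tau$ over $(t,t+s)$. From $v+\Delta_s\gamma=\rho\tau^s$ we obtain
\[
 |\Delta_s\gamma|^2=\rho^2-v^2-\rho^2(1-|\tau^s|^2)-2v\re\Delta_s\gamma .
\]
By Poincar\'e's inequality in $t$, we have $0\le\rho^2(1-|\tau^s|^2)\le s\int_t^{t+s}|\gamma_{tt}|^2$. The integral of $\Delta_s\gamma$ in $t$ telescopes, so by Poincar\'e's inequality in $r$,
\[
 \int_I\Big|\int_0^{P-s}\Delta_s\gamma\ud t\Big|\ud r\le C(\J/s)^{1/2}\le s^2\J+Cs^{-3}.
\]
Thus~\eqref{transfer} holds with $\alpha=Cs^2$ and $\beta=(P-s)\int_I\varphi(\rho^2-v^2)+Cs^{-3}$. Letting $P\to\infty$ in~\eqref{transfer2} and taking the supremum over $\varphi$ proves the first estimate.
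\end{proof}

\section{Discussion}

At order $h$, the material enters only through the relaxed solution and one bending modulus, $f_{22}-f_{23}^2/f_{33}$. This is the plane strain modulus of the uniaxially stretched state. For a stationary minimizer, the constraint~\eqref{constraint} implies $\EE|\gamma_t|^2=\rho^2-v^2$. Keeping only this averaged identity leads to a problem of the type studied in~\cite{Bella,BM,Mar}, whose value is therefore a lower bound for $m_*$.

Our description of $\En_1$ is variational and not in closed form. Each $m(P)/P$ bounds $m_*$ from below, and each periodic admissible profile bounds it from above. We have not shown that periodic profiles come arbitrarily close to $m_*$, and we have no rate for the remainder $o(h)$.

Finally, the admissible class is that of~\cite{BK}. It requires $\det Du>0$ a.e., but neither continuity nor injectivity. The upper bound uses this freedom: the limiting curves may cross themselves, and Lemma~\ref{lm-det} modifies the deformation on a small set by convex integration. If interpenetration is forbidden, our lower bound and Theorem~\ref{thm-cascade} remain valid. It would be interesting to know whether the prefactor changes.

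\section*{Appendix}

\setcounter{lemma}{0}
\setcounter{equation}{0}
\renewcommand{\thelemma}{A.\arabic{lemma}}
\renewcommand{\theequation}{A.\arabic{equation}}

Here we prove Lemma~\ref{lm-phi} and record the two external results used in Section~\ref{sec-3d}.

\begin{proof}[Proof of Lemma~\ref{lm-phi}]
Let $\sigma_3=0$ and $\Sigma=\diag(\sigma_1,\sigma_2,\sigma_3)$. By Ball~\cite{Ball}, $W$ is $C^2$ on $\{\det F>0\}$, with $DW(\Lambda)=\Sigma$ and
\[
 Q_r(G)=\sum_{i,j}f_{ij}G_{ii}G_{jj}+\sum_{i<j}\bigg[\frac{\sigma_i-\sigma_j}{\lambda_i-\lambda_j}\frac{(G_{ij}+G_{ji})^2}2+\frac{\sigma_i+\sigma_j}{\lambda_i+\lambda_j}\frac{(G_{ij}-G_{ji})^2}2\bigg].
\]
The first quotient means $f_{ii}-f_{ij}$ when $\lambda_i=\lambda_j$. By (H1) it is positive, uniformly in $r$. The second quotient is uniformly positive except for $(i,j)=(2,3)$, where it vanishes exactly when $r\notin\T$. Completing the squares gives (iii).

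Let $\det F>0$, and let $\mu$ be the vector of singular values of $F$, ordered like $\sigma$. Von Neumann's trace inequality gives $\operatorname{tr}(\Sigma F)\le\sigma\cdot\mu$. Hence
\begin{equation}\label{vN}
 \Phi(r,F)\ge f(\mu)-\sigma\cdot\mu+g(\sigma_1,\sigma_2)\ge0 .
\end{equation}
Suppose $\Phi(r,F)=0$. Then $\mu=\lambda$, so $F=R_1\Lambda R_2^T$ with $R_1,R_2\in SO(3)$. Since $F$ minimizes $\Phi(r,\cdot)$, we have $\Sigma=DW(F)=R_1\Sigma R_2^T$. It follows that $R_2$ commutes with $\Sigma^2$, and hence with $\Sigma$ and $\Lambda$. Thus $F=R\Lambda$ with $R=R_1R_2^T$ and $R\Sigma=\Sigma$. This means $R\in K$, and $R$ is the identity if $r\in\T$.

Now let $r_n\to r$ and $\Phi(r_n,F_n)\to0$. By~\eqref{vN} and strict convexity, the singular values of $F_n$ approach those of $\Lambda(r)$. So $F_n$ stays in a compact subset of $\{\det F>0\}$, and its limit points are zeros of $\Phi(r,\cdot)$. This proves (ii).

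For large $F$, statement (i) follows from (H2). If it fails for bounded $F$, there are $r_n\to r$ and bounded $F_n$ with
\[
 \Phi(r_n,F_n)<\tfrac1n\dist^2(F_n,K\Lambda(r_n)).
\]
If $r\in\T$, then $F_n\to\Lambda(r)$. This is impossible, because $Q_r$ is positive definite.

If $r\notin\T$, write $F_n=R_{\tau_n}B$ with $B=\Lambda(r_n)+G$ and $|G|=\dist(F_n,K\Lambda(r_n))\to0$. Optimality of $\tau_n$ gives $\lambda_2G_{32}=\lambda_3G_{23}$. On this subspace $Q_{r_n}$ is uniformly positive definite, so $\Phi(r_n,B)\ge c|G|^2$. Moreover,
\[
 \Phi(r_n,F_n)-\Phi(r_n,B)=\sigma_2(r_n)\big(B_{22}-(R_{\tau_n}B)_{22}\big)\ge\sigma_2(r_n)\big(B_{22}-|B_{22}+iB_{32}|\big)\ge-C\sigma_2(r_n)|G|^2 .
\]
Since $\sigma_2(r_n)\to0$, we again have a contradiction.
\end{proof}

\begin{lemma}[Rigidity]\label{lm-rigid}
Let $V\subset\R^3$ be a rectangular box and $u\in W^{1,p}(V;\R^3)$. There is $R\in SO(3)$ such that
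\[
 \int_V\omega(|Du-R|)\le C\int_V\omega(\dist(Du,SO(3))),
\]
where $C$ depends only on $p$ and on a bound for the ratios of the sides of $V$.
\end{lemma}

\begin{proof}
For a fixed cube this is the rigidity estimate of~\cite{ADD}, which extends that of~\cite{FJM}; the function $g_p$ used there is comparable to $\omega$. The constant is invariant under dilations. Cover $V$ by a bounded number of overlapping cubes contained in $V$, and compare the rotations on the overlaps.
\end{proof}

\begin{lemma}[Positivity of the determinant]\label{lm-det}
Let $\widehat W=\min\{W,C_0(1+|F|^2)\}$ with $C_0$ large enough, depending only on $f$. Then $\inf E_h\le\widehat E_h(u)$ for every $u\in H^1(\Omega_h;\R^3)$.
\end{lemma}

\begin{proof}
We use the following case of the convex integration theorem of~\cite[Sections 4 and 5]{KRW}, with exponent $2$ in dimension $3$. On the unit cube $V$, for every matrix $F$ there is $\phi\in H^1_0(V;\R^3)$ such that
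\[
 \det(F+D\phi)=1\ \text{ a.e.},\qquad\int_V|D\phi|^2\le C|\det F-1|^{2/3},
\]
with $C$ independent of $F$. By (H2), $\int_VW(F+D\phi)\le C_0(1+|F|^2)$ if $C_0$ is large.

The density $\widehat W$ is upper semicontinuous and has at most quadratic growth. So $\widehat E_h$ is upper semicontinuous under strong convergence in $H^1$. We may therefore assume that $u$ is continuous and piecewise affine, with finitely many pieces. Consider a piece on which $Du=F$ and $\widehat W(F)<W(F)$. Fill it, up to a null set, with disjoint cubes, and add to $u$ a rescaled copy of $\phi$ on each cube. Doing this on all such pieces gives $\tilde u\in H^1$ with the same boundary values as $u$ and with $E_h(\tilde u)\le\widehat E_h(u)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADD} V. Agostiniani, G. Dal Maso, and A. DeSimone, \emph{Linear elasticity obtained from finite elasticity by $\Gamma$-convergence under weak coerciveness conditions}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{29} (2012), 715--735.

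\bibitem{AM} G. Alberti and S. M\"uller, \emph{A new approach to variational problems with multiple scales}, Comm. Pure Appl. Math. \textbf{54} (2001), 761--825.

\bibitem{Ball} J. M. Ball, \emph{Differentiability properties of symmetric and isotropic functions}, Duke Math. J. \textbf{51} (1984), 699--728.

\bibitem{Bella} P. Bella, \emph{The transition between planar and wrinkled regions in a uniaxially stretched thin elastic film}, Arch. Ration. Mech. Anal. \textbf{216} (2015), 623--672.

\bibitem{BK} P. Bella and R. V. Kohn, \emph{Wrinkles as a relaxation of compressive stresses in an annular thin film}, arXiv:1202.3160. Published as \emph{Wrinkles as the result of compressive stresses in an annular thin film}, Comm. Pure Appl. Math. \textbf{67} (2014), 693--747. We refer to the arXiv version.

\bibitem{BM} P. Bella and R. Marziani, \emph{$\Gamma$-convergence for plane to wrinkles transition problem}, arXiv:2312.06469.

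\bibitem{BCDM} H. Ben Belgacem, S. Conti, A. DeSimone, and S. M\"uller, \emph{Energy scaling of compressed elastic films---three-dimensional elasticity and reduced theories}, Arch. Ration. Mech. Anal. \textbf{164} (2002), 1--37.

\bibitem{Dav} B. Davidovitch, R. D. Schroll, D. Vella, M. Adda-Bedia, and E. Cerda, \emph{Prototypical model for tensional wrinkling in thin sheets}, Proc. Natl. Acad. Sci. USA \textbf{108} (2011), 18227--18232.

\bibitem{EW} M. Einsiedler and T. Ward, \emph{Ergodic theory with a view towards number theory}, Graduate Texts in Mathematics 259, Springer, 2011.

\bibitem{FJM} G. Friesecke, R. D. James, and S. M\"uller, \emph{A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity}, Comm. Pure Appl. Math. \textbf{55} (2002), 1461--1506.

\bibitem{KRW} K. Koumatos, F. Rindler, and E. Wiedemann, \emph{Differential inclusions and Young measures involving prescribed Jacobians}, SIAM J. Math. Anal. \textbf{47} (2015), 1169--1195; arXiv:1312.1820.

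\bibitem{Mar} R. Marziani, \emph{Wrinkling in the Lam\'e problem: a $\Gamma$-convergence approach}, arXiv:2605.19598 (2026).

\bibitem{Pipkin} A. C. Pipkin, \emph{The relaxed energy density for isotropic elastic membranes}, IMA J. Appl. Math. \textbf{36} (1986), 85--99.

\bibitem{SS} E. Sandier and S. Serfaty, \emph{From the Ginzburg--Landau model to vortex lattice problems}, Comm. Math. Phys. \textbf{313} (2012), 635--743.

\end{thebibliography}

\end{document}
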